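\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\C{\mathbb{C}}
\def\F{\mathbb{F}}
\def\A{\mathbb{A}}
\def\T{\mathbb{T}}
\def\O{\mathcal{O}}
\def\cA{\mathcal{A}}
\def\cH{\mathcal{H}}
\def\cS{\mathcal{S}}
\def\cL{\mathcal{L}}
\def\m{\mathfrak{m}}
\def\fa{\mathfrak{a}}
\def\fn{\mathfrak{n}}
\def\bG{\mathbf{G}}
\def\bK{\mathbf{K}}
\def\bI{\mathbf{I}}
\def\GL{\mathrm{GL}}
\def\SL{\mathrm{SL}}
\def\Fr{\mathrm{Fr}}
\def\St{\mathrm{St}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Art}{Art}
\DeclareMathOperator{\cond}{cond}
\DeclareMathOperator{\sw}{sw}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

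\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}

\title[Level optimization for all primes]{Level optimization in the totally real case:\\ all primes and torsion coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove level optimization outside $\ell$ for irreducible mod $\ell$ representations attached to Hilbert modular forms, for every prime $\ell$, apart from an explicit class of dihedral representations. In that class one auxiliary prime suffices, and we give examples where it is necessary. For eigenclasses with torsion coefficients there is no exception. We define an Artin conductor for two dimensional Galois representations modulo $\lambda^n$, with arbitrary ramification, and show that it is exactly the optimal level.
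\end{abstract}
\maketitle

\section{Introduction}
We study the smallest level at which a system of Hecke eigenvalues modulo $\ell$, or modulo a power of $\ell$, can be found among Hilbert modular forms. Throughout, $F\neq\Q$ is a totally real field, $\ell$ is an arbitrary prime, and $\F=\bar\F_\ell$. We fix an isomorphism $\C\simeq\bar\Q_\ell$.

Let $\pi$ be a cuspidal representation of $\GL_2(\A_F)$ of infinity type $(k,w)$, where $k_\iota\geq2$ and $k_\iota\equiv w \bmod 2$ for all infinite places $\iota$. Let $\omega_\pi$ be its central character and $\rho_\pi$ its $\ell$-adic Galois representation. We say that $\pi$ {\it gives} an irreducible representation $\bar\rho:G_F\to\GL_2(\F)$ if $\rho_\pi$ reduces to $\bar\rho$. In that case $\cond\pi_v\geq\Art\bar\rho|_{G_v}$ for $v\nmid\ell$ \cite{C3}. Level optimization asks for equality, without any change of the weight or of the level at $\ell$.

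As in \cite{BDJ}, \cite{DR}, one class of representations has to be set apart. We call $\bar\rho$ {\it badly dihedral} if it is induced from a totally imaginary quadratic extension $L=F(\gamma)$ such that $\gamma^\ell\in F$ and $\gamma\O_L$ comes from a fractional ideal of $F$. For odd $\ell$ this means $L=F(\zeta_\ell)$. For $\ell=2$ there are finitely many such fields, and $\bar\rho$ determines $L$, because its projective image is dihedral of order twice an odd number.

\begin{thm}[Theorem A]
Let $\bar\rho$ be irreducible and given by a cuspidal representation $\pi$ of infinity type $(k,w)$, with $(\pi^\infty)^K\neq0$ for an open subgroup $K=\prod K_v$ of $\prod\GL_2(o_v)$. Let $\Sigma$ be any set of finite places prime to $\ell$. Put $a_v=\Art\bar\rho|_{G_v}$ and
$$\fn=\prod_{v\in\Sigma}v^{a_v},\qquad K'=\prod_{v\in\Sigma}K_1(v^{a_v})\times\prod_{v\notin\Sigma}K_v .$$
Let $\omega$ be a Hecke character, trivial on the scalars in $K'$, such that $\omega/\omega_\pi$ has $\ell$-power order and is trivial at infinity. In each of the following cases there is a cuspidal representation $\pi'$ of infinity type $(k,w)$ giving $\bar\rho$ with $(\pi'^\infty)^{K'}\neq0$, and hence with $\cond\pi'_v=a_v$ for all $v\in\Sigma$.
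\begin{enumerate}
\item $\bar\rho$ is not badly dihedral.
\item $\bar\rho$ is badly dihedral, and some prime factor of $\fn$ does not split in $L$.
\item $\bar\rho$ is badly dihedral, and there is no unit $\gamma\in\O_L^\times\setminus F$ with $\gamma^\ell\in F$ and $N_{L/F}(\gamma-1)\in\fn$.
\item $[F:\Q]$ is even and $k=(2,\dots,2)$.
\end{enumerate}
In cases (1) and (2) one can take $\omega_{\pi'}=\omega$. For every badly dihedral $\bar\rho$ and every $y\nmid\ell$ which does not split in $L$, there is such a $\pi'$, with $\omega_{\pi'}=\omega$, if $K'$ is replaced by $K'\cap K_0(y)$.
\end{thm}

The existence of $\omega$ is necessary for the conclusion. It is automatic unless $\ell=2$ and $w$ is odd: divide $\omega_\pi$ by the $\ell$-primary component of its finite order part.

For odd $\ell$, case (1) is the theorem of Fujiwara \cite{F}, Jarvis \cite{J1}, \cite{J2} and Rajaei \cite{Ra}, which extends the work of Ribet \cite{Ri} and Carayol \cite{C3} over $\Q$. For $\ell=2$, Jarvis \cite{J3}, following Buzzard \cite{Bu}, reduced the problem to a multiplicity one hypothesis. Automorphy lifting theorems give lifts of prescribed type, but under hypotheses on the image of $\bar\rho$; see \cite{G}.

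One would like to remove the conditions (1)--(4) altogether. This is not possible.

\begin{thm}[Theorem A$'$]
Consider either of the following cases.
\begin{itemize}
\item[(i)] $\ell=2$, $F$ is the cubic subfield of $\Q(\zeta_{13})$, and $L=F(\sqrt{-1})$.
\item[(ii)] $\ell=3$, $F=\Q(\theta)$ with $\theta^3-\theta^2-6\theta+3=0$, and $L=F(\sqrt{-3})$.
\end{itemize}
There is an irreducible $\bar\rho$, unramified outside $\ell$, which for every place $y\nmid\ell$ inert in $L$ is given by a cuspidal representation of parallel weight two, conductor $y$ and trivial central character. But $F$ has no cuspidal representation of parallel weight two and conductor one.
\end{thm}

It was known that the character cannot always be prescribed in the badly dihedral case (\cite{C3}; see also \cite{DR}). In theorem A$'$ the conductor itself cannot be attained.

The exception comes only from lifting to characteristic zero. To state the result for torsion coefficients, let $\O$ be the coefficient ring of section \ref{sec-not}, with maximal ideal $\lambda$, and put $A=\O/\lambda^n$. One first needs a conductor for representations over $A$, a problem raised in \cite{TW}.

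\begin{dfn}\label{dfn-art}
For $v\nmid\ell$ and a continuous $r:G_v\to\GL_2(A)$ with reduction $\bar r$, put $\Art r=\sw\bar r+j(r)$. Here $\sw$ is the Swan conductor, and
\begin{itemize}
\item $j(r)=0$ if $r$ is unramified;
\item $j(r)=1$ if $r$ is ramified and $G_v$ acts on $r/r^{I_v}$ by the product of $\det r$ and an unramified character $G_v\to A^\times$;
\item $j(r)=2$ otherwise.
\end{itemize}
\end{dfn}

For $n=1$ this is the usual Artin conductor. For $n>1$ it is not determined by $r|_{I_v}$. For instance, let $n=2$, let $\chi\equiv1 \bmod \lambda$ be a ramified character, and let $\mu$ be unramified. Then $\chi\mu\oplus\chi^{-1}$ has conductor $1$ if $\mu\equiv 1\bmod\lambda$, and conductor $2$ otherwise.

Let $D$ be a quaternion algebra over $F$ which is split at $d\leq1$ infinite places, and let $X_K$ be the associated finite set or Shimura curve. For a smooth $\O[K]$-module $V$ of finite length put
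$$\cS(K,V)=\Big(\varinjlim_{K''}H^d(X_{K''},V)\Big)^K .$$
We say that $\rho:G_F\to\GL_2(A)$ {\it occurs in level $K$ and weight $V$} if some $f\in\cS(K,V)$ with annihilator $\lambda^n$ satisfies $T_zf=\tr\rho(\Fr_z)f$ and $q_zS_zf=\det\rho(\Fr_z)f$ for almost all places $z$.

\begin{thm}[Theorem B]
Let $\rho:G_F\to\GL_2(A)$ have irreducible reduction, and let $v\nmid\ell$ be split in $D$. Assume that $\rho$ occurs in level $K_vK^v$ and weight $V$, where $K_v$ acts trivially on $V$. Then $\rho$ occurs in level $K_1(v^c)K^v$ and weight $V$ if and only if $c\geq\Art\rho|_{G_v}$.
\end{thm}

Earlier results modulo $\lambda^n$, such as \cite{Du}, \cite{DY}, \cite{CP}, \cite{Th} and \cite{DoT}, remove a place at which $\rho$ is unramified, under various further hypotheses.

Theorem B follows from a description of the whole action of $\GL_2(F_v)$. Let $\m$ be the maximal ideal of the Hecke algebra attached to $\bar\rho$. Let $\cA_v$ be the family of Emerton--Helm and Helm--Moss over the local lifting ring $R_v$, and let $\Wh$ be the functor of Whittaker coinvariants. Both are recalled in \ref{sub-local}.

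\begin{thm}[Theorem C]
Let $\bar\rho$ be irreducible and modular.
\begin{enumerate}
\item Put $\cH_\infty=\varinjlim_KH^d(X_K,\O)_\m$. For every $v\nmid\ell$ split in $D$ there is a natural isomorphism $\cA_v\otimes_{R_v}\Wh(\cH_\infty)\simeq\cH_\infty$ of $\GL_2(F_v)$-modules.
\item Let $\bar\pi$ be the modified mod $\ell$ local Langlands correspondence of \cite{EH}. Then
$$\varinjlim_KH^d(X_K,\F)[\m]\simeq\Pi_0\otimes\sideset{}{'}\bigotimes_{v\nmid\ell\,\mathrm{disc}D}\bar\pi(\bar\rho|_{G_v})$$
for a smooth representation $\Pi_0$ of $\prod_{v\mid\ell\,\mathrm{disc}D}D_v^\times$.
\end{enumerate}
\end{thm}

Assertion (2) is the part of \cite[Conjecture 4.9]{BDJ} which concerns the split places outside $\ell$. The model for theorem C, and for the use of Ihara's lemma in its proof, is Emerton's work on modular curves \cite{E}. Ihara's lemma for Shimura curves is proved in \cite{MS} under a hypothesis on the image. We prove what we need of it along the way.

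We do not treat the places dividing $\ell$. For the badly dihedral representations outside (2)--(4) we do not decide in general whether the auxiliary place is needed.
\medskip

The main global step is an exact form of Mazur's principle (theorem \ref{thm-mazur}). As in \cite{Ri}, it is proved by comparing the two kinds of bad reduction of Shimura curves at $v$. The comparison passes through an auxiliary place with non-scalar Frobenius, which exists for every $\ell$. Such places were used in \cite{Bu} and \cite{H1}, and our way of changing the quaternion algebra is close to the reciprocity laws of \cite{BD}. We follow individual classes through this change, and never count multiplicities. Theorem C is deduced in section \ref{sec-C}, and theorem B becomes a local computation. Theorems A and A$'$ then depend on the elliptic points of $X_K$.

\section{Notations}\label{sec-not}
For a finite place $v$ we write $o_v$, $m_v$, $p_v$, $k(v)$ and $q_v$ for the integer ring of $F_v$, its maximal ideal, a uniformizer, the residue field and its order. $G_v\supset I_v$ are the decomposition and inertia groups. $\Fr_v$ is a geometric Frobenius element corresponding to $p_v$, and $\sigma_v\in I_v$ lifts a generator of $\Z_\ell(1)$. The subgroups $K_0(v^c)$, $K_1(v^c)$, $K_{11}(v^c)$, $K(v^c)$ of $\GL_2(o_v)$ consist of the matrices congruent to $\mat{*}{*}{0}{*}$, $\mat{*}{*}{0}{1}$, $\mat{1}{*}{0}{1}$, $\mat1001$ modulo $m_v^c$. (The group $K_1$ of \cite{F} is conjugate to ours.)

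$E$ is a sufficiently large finite extension of the completed maximal unramified extension of $\Q_\ell$. Its integer ring is $\O$, and $\O/\lambda=\F$. Invariants and coinvariants are denoted by superscripts and subscripts. For a $2\times2$ matrix $g$ put $g^\dagger=\tr g-g$, so that $gg^\dagger=\det g$.

The Langlands correspondence is normalized as in \cite{F}. If $\pi_z$ is spherical, $\rho_\pi(\Fr_z)$ has characteristic polynomial $X^2-T_zX+q_zS_z$. The representation $\St\otimes\chi$ corresponds to a non-split extension with subrepresentation $\chi$ and quotient $\chi(-1)$. The contragredient corresponds to $r^*=r^\vee(-1)$. We use local-global compatibility outside $\ell$ freely (\cite{C2}, \cite{Ta}).

\section{Preliminaries}
\subsection{Shimura curves and Hecke algebras}
Fix an infinite place $\iota$. Our quaternion algebras $D$ are ramified at all other infinite places, and
$$X_K=D^\times_+\backslash\,\mathfrak H^d\times D^\times(\A^\infty)/K .$$
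Here $\mathfrak H$ is the upper half plane, and $D_+^\times$ is the group of elements of totally positive reduced norm. We call $K$ {\it neat} if the groups $(D_+^\times\cap gKg^{-1})/(F^\times\cap K)$ are all torsion free.

Fix an irreducible modular $\bar\rho$. Functions which factor through the reduced norm carry only reducible systems of eigenvalues. The same holds for $H^0$ and $H^2$ of a Shimura curve. So all these vanish after localization at $\m$. For neat $K$, the module $H(K)=H^d(X_K,\O)_\m$ is therefore $\O$-free, and its formation commutes with change of coefficients.

\begin{lem}\label{lem-proj}
Let $K$ be neat, and let a finite group $\Delta$ act on $X_K$ by right translations, with stabilizers of order prime to $\ell$. Then $H(K)$ is a projective $\O[\Delta]$-module. If the action is free, pull-back and trace identify $H^d(X_K/\Delta,\O)_\m$ with $H(K)^\Delta$ and with $H(K)_\Delta$.
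\end{lem}
\begin{proof}
An $\ell$-Sylow subgroup $\Delta'$ acts freely. By the Hochschild--Serre spectral sequence, $H^1(\Delta',H(K)/\lambda)=H^{d+1}(X_K/\Delta',\F)_\m=0$. So $H(K)$ is free over $\O[\Delta']$. The same spectral sequence gives the assertion on invariants. For a projective module, the norm identifies coinvariants with invariants.
\end{proof}

Let $\T$ be the inverse limit, over all levels, of the localized Hecke algebras of $\GL_2/F$ in parallel weight two with $w=0$. Each of these algebras is reduced and finite flat over $\O$. By the Chebotarev density theorem it is generated by the $T_z$, $S_z$ outside any finite set of places. By \cite{C4} there is $\rho_\T:G_F\to\GL_2(\T)$ with the expected traces and determinants. By the Jacquet--Langlands correspondence, $\T$ acts on every $H(K)$.

For $d=1$ we normalize the canonical model so that $H(K)\otimes\bar E=\bigoplus_\pi\rho_\pi\otimes(\pi^{\infty})^K$, where $\pi$ runs over representations of $D^\times(\A)$. Since $\rho_\T(G_F)$ spans $M_2(\T)$, Morita equivalence gives
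$$H(K)=\rho_\T\otimes_\T M(K),\qquad M(K)=\Hom_{\T[G_F]}(\rho_\T,H(K)).$$
For $d=0$ put $M(K)=H(K)$. In both cases the $\O$-dual of $H(K)$ is the corresponding module for $\bar\rho^*$.

\subsection{Bad reduction}\label{sub-bad}
Let $z\nmid\ell$ be split in $D$, with $K_z=\GL_2(o_z)$. Let $D^{(z)}$ be obtained from $D$ by changing the invariants at $z$ and $\iota$. We give it the maximal level at $z$ and the level $K^z$ elsewhere. Write $M$, $M_0$, $M'$ for the modules attached to $(D,K)$, $(D,K_0(z)K^z)$ and $D^{(z)}$, and similarly $H$, $H_0$, $H'$. Put
$$\Phi=\rho_\T(\Fr_z),\qquad\nu=\rho_\T(\sigma_z)-1,\qquad W=\mat{0}{1}{p_z}{0},$$
and $q=q_z$, $T=T_z$, $S=S_z$. On $M_0$ we have $W^2=S$. Let $M[W]=M\oplus WM$ be the formal sum, with $W^2=S$. Pull-back and the trace $\mathrm{Tr}:M_0\to M$ give $W$-linear maps
$$i:M[W]\to M_0,\qquad\delta:M_0\to M[W],\quad\delta(x)=\mathrm{Tr}(Wx)+W\,\mathrm{Tr}(x),$$
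and $\delta i=T+(q+1)W$. After inverting $\ell$, $i$ is an isomorphism onto the $z$-old part, and $\ker\delta$ is the $z$-new part. A $z$-new $\pi$ has $\pi_z=\St\otimes\chi$ with $\chi$ unramified, and $W$ acts on its Iwahori fixed line by $-\chi(p_z)$. Hence
\begin{equation}\label{eq-new}
\Phi+W=0\quad\text{on the kernel of $\nu$ in $\rho_\T\otimes\ker\delta$.}
\end{equation}

We use the following known description of the bad reduction. It requires $K^z$ to be sufficiently small, which can be arranged by shrinking $K$ outside any given finite set of places.

\begin{prop}\label{prop-bad}
The following hold, compatibly with all Hecke correspondences away from $z$, including those which change the level.
\begin{itemize}
\item[(a)] Let $d=0$. There is an exact sequence $0\to\coker i\to H'\to\ker\delta\to0$. Up to a unit, $\nu$ is the composite $H'\to\ker\delta\subset M_0\to\coker i\to H'$. The map $\delta$ is surjective.
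\item[(b)] Let $d=1$, and consider $\nu$ on $H_0$. Then $\im\nu\simeq M'$, and there is an exact sequence
$$0\to\im\nu\to\ker\nu\xrightarrow{\ \res\ }H[W]\to0$$
such that $\res\circ\, i=\Phi+W$.
\end{itemize}
\end{prop}

Both parts come from the Picard--Lefschetz formula for a regular semistable model; see \cite{Ri}, \cite{J1}, \cite{Ra}.

In (a) the model is that of \v Cerednik--Drinfeld (\cite{BZ}, \cite{Va}). Its components are rational. Its dual graph has edges $X_{K_0(z)K^z}$, and its vertices form two copies of $X_K$. The modules $\coker i$, $\ker\delta$, $\coker\delta$ are the localizations of $H^1$, $H_1$, $H_0$ of this graph. The last one vanishes by strong approximation.

In (b) the special fiber consists of two copies of the reduction of $X_K$, exchanged by $W$. They meet along the finite set attached to $D^{(z)}$ (\cite[\S\S9--11]{C1}). The module $\ker\nu$ is the localized $H^1$ of the special fiber. If $\jmath$ is the inclusion of the copy on which the projection to $X_K$ is the identity, then $\res(x)=\jmath^*(Wx)+W\jmath^*(x)$. The formula for $\res\circ\, i$ says that on this copy the second projection is the Frobenius morphism. This is the congruence relation, in the normalization $T=\Phi+qS\Phi^{-1}$.

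\begin{lem}\label{lem-ires}
For $d=1$ we have $i\circ\res=\Phi+W$ on $\ker\nu\subset H_0$.
\end{lem}
\begin{proof}
The two sides agree on $iH[W]$ by \ref{prop-bad} (b). Both vanish on $\im\nu$, by \eqref{eq-new}. These two submodules span $\ker\nu\otimes E$, and $H_0$ is torsion free.
\end{proof}

\subsection{The local family}\label{sub-local}
Fix $v\nmid\ell$. Put $q=q_v$, $\bG=\GL_2(F_v)$, $\bG'=\SL_2(F_v)$, $\bK=\GL_2(o_v)$, $\bI=K_0(v)$ and $\bI_1=K_{11}(v)$. Fix a character $F_v\to\O^\times$ of conductor $o_v$, viewed as a character of the upper unipotent subgroup. For a smooth $\O[\bG]$-module $N$, let $\Wh N$ be the coinvariants for this character, and let $[f]$ be the class of $f\in N$. The functor $\Wh$ is exact and commutes with tensor products.

The Kirillov function $a\mapsto[\diag(a,1)f]$ vanishes identically if and only if $f\in N^{\bG'}$ (see \cite[\S3.1]{EH}). In particular $\Wh N=0$ if and only if $\bG'$ acts trivially on $N$.

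For $0\neq a\in o_v$ let $U(a)=\sum_{b\in o_v/a}\mat ab01$, acting on the vectors fixed by $K_{11}(v^c)$, $c\geq1$. These operators are multiplicative in $a$. We put $U=U(p_v)$. The Kirillov function of such a vector is supported in $o_v$, and $[U(a)f]=|a|^{-1}[\diag(a,1)f]$. So we have the expansion principle:
\begin{equation}\label{eq-exp}
\text{if $N^{\bG'}=0$ and $[U(a)f]=0$ for all $a$, then $f=0$.}
\end{equation}

Put $\bar r=\bar\rho|_{G_v}$. Let $R^\square$ be its universal lifting ring, and $R=R_v$ the largest reduced $\O$-flat quotient, with its representation $r_R$. The restriction of $\rho_\T$ makes $\T$ an $R$-algebra. Let $\fa\subset R$ be the ideal generated by the entries of $r_R(\sigma)-1$ for $\sigma\in I_v$. For a point $x:R\to\bar E$, let $\pi_x$ be the irreducible generic representation of $\bG$ whose parameter has the same semisimplification as $r_x$.

We use the following theorem of Helm and Moss (\cite[Theorem 6.3]{H2}, together with \cite[Conjecture 7.5]{H2}, proved in \cite{HM}). {\it There is an admissible $R[\bG]$-module $\tilde\cA$ with $\Wh\tilde\cA\simeq R$ and $\tilde\cA_{\bG'}=0$, such that the generic constituent of $\tilde\cA\otimes_x\bar E$ is $\pi_x$ for every $x$.}

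Put $\cA=\cA_v=\tilde\cA/\tilde\cA^{\bG'}$. This is an admissible $R[\bG]$-module with the following properties.
\begin{itemize}
\item[F-1)] $\Wh\cA=R$ and $\cA_{\bG'}=0$.
\item[F-2)] For every $x$ there is a non-zero map $\cA\otimes_x\bar E\to\pi_x$, and the resulting map $\cA\to\prod_x\pi_x$ is injective.
\end{itemize}
Indeed, the Kirillov model of $\tilde\cA\otimes_x\bar E$ has one generic constituent and no non-generic subrepresentation or quotient, so it is $\pi_x$. Moreover $\cA$ is a space of $R$-valued Kirillov functions, and the points $x$ separate the elements of $R$. We call any admissible module with F-1) and F-2) a {\it family} for $r_R$.

Letting $g$ act through ${}^tg^{-1}$ turns $\cA$ into a family $\cA^*$ for $r_R^*$, with specializations $\pi_x^\vee$. For an $R$-module $Q$, let $\Pi(Q)$ be the module of smooth vectors in $\Hom_R(\cA^*,Q)$. Then $\Pi(Q)^{\bG'}=0$, and $\Pi(Q)^{J}=\Hom_R(\cA^*_J,Q)$ for every compact open subgroup $J$.

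If an element $g$ of the Weil group has image $a\in o_v$ under class field theory, write $U(g)=U(a)$.

\begin{lem}\label{lem-ES}
For two such elements $g$, $h$, the entries of the matrix
\begin{equation}\label{eq-ES}
\big(r_R(g)-U(g)\big)\big(r_R(h)^\dagger-U(h)\big)
\end{equation}
annihilate $\cA^{\bI_1}$ and $\Pi(Q)^{\bI_1}$.
\end{lem}
\begin{proof}
By F-2) for $\cA$ and $\cA^*$, it suffices to treat $\pi_x^{\bI_1}$. If this is non-zero, $r_x$ is reducible and tame. Suppose first that inertia acts by scalars. After a twist $r_x$ is unramified, and $U$ is killed by the characteristic polynomial of $\Phi=r_x(\Fr_v)$. This holds even on the full principal series. The matrix \eqref{eq-ES} is a multiple of $(\Phi-U)(\Phi-U)^\dagger=0$.

Otherwise $\pi_x^{\bI_1}$ is a sum of lines, on each of which $U(\cdot)$ acts by a character $\chi$ which is a subrepresentation of $r_x$. The second factor of \eqref{eq-ES} maps $r_x$ into $\chi$, and the first factor kills $\chi$.
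\end{proof}

The next proof is a form of the doubling argument of \cite{Wi}.

\begin{lem}\label{lem-unr}
$\fa\cA_\bK=0$.
\end{lem}
\begin{proof}
Let $p:\cA\to\cA_\bK$ be the projection, and let $f\in\cA^{\bI_1}$. Then $p(Uf)=q\,p(Wf)$. Apply $p$ to \eqref{eq-ES} with $g=\sigma\in I_v$ and $h=\Fr_v$. We get
$$\big(r_R(\sigma)-1\big)\big(r_R(\Fr_v)^\dagger\,p(f)-q\,p(Wf)\big)=0 .$$
The map $(p,pW):\cA^{\bI_1}\to\cA_\bK^{\oplus2}$ is onto, because $\bK$ and $W^{-1}\bK W$ generate a group containing $\bG'$. So we can take $p(f)=0$ and $p(Wf)$ arbitrary.
\end{proof}

\section{Mazur principle}
\subsection{Auxiliary places}
A place $u\nmid\ell$ is {\it auxiliary} for $(D,K)$ if $D$ is split at $u$, $K_u=\GL_2(o_u)$, $\bar\rho$ is unramified at $u$, $q_u\equiv-1\bmod\ell$, and $\bar\rho(\Fr_u)$ is non-scalar of trace zero. Such a place is also auxiliary for $\bar\rho^*$.

There are infinitely many auxiliary places. For odd $\ell$, apply the Chebotarev density theorem to a complex conjugation. For $\ell=2$ the image of $\bar\rho$ has even order, since a group of odd order has no irreducible representation of dimension two over $\F$. An element of order two in $\GL_2(\F)$ is non-scalar of trace zero.

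In this subsection we use the notation of \ref{sub-bad} with $z=u$ auxiliary. Choose $e\in\rho_\T$ such that $e,\Phi e$ is a basis. Let $\tau\in\m$ be the coefficient of $\Phi e$ in $\nu e$.

\begin{lem}\label{lem-tau}
Let $Y$ be a $\T$-stable lattice in a finite sum of eigenspaces belonging to representations $\pi$ with $\pi_u=\St\otimes\chi$, $\chi$ unramified. Assume that $Y$ is stable under the operator $U_u$ which acts on each eigenspace by $\chi(p_u)$. Then $\tau$ is injective on $Y$, and for $\nu$ acting on $\rho_\T\otimes Y$ there are natural isomorphisms
$$(\rho_\T\otimes Y)/\ker\nu\simeq Y,\qquad\ker\nu/\im\nu\simeq Y/\tau Y .$$
\end{lem}
\begin{proof}
By local-global compatibility, $\nu(\Phi-qU_u)$, $(\Phi-U_u)\nu$ and $(\Phi-U_u)(\Phi-qU_u)$ vanish. Use the basis $e$, $e_1=(\Phi-qU_u)e$. Then $\nu e_1=0$ and $\nu e=\tau e_1+\tau'e$ for some $\tau'$. Applying $\Phi-U_u$ gives $\tau'=0$. Since $\nu\neq0$ in each $\rho_\pi$, $\tau$ is injective. Thus $\ker\nu=e_1\otimes Y$ and $\im\nu=e_1\otimes\tau Y$.
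\end{proof}

\begin{prop}\label{prop-switch}
Put $t=T+(q+1)W$. For $d=0$ and for $d=1$ there is an isomorphism of $\T$-modules
$$M[W]/t\,M[W]\simeq M'/\tau M',$$
compatible with Hecke correspondences away from $u$. The operators $t$ and $\tau$ are injective and topologically nilpotent.
\end{prop}
\begin{proof}
Let $d=0$. Lemma \ref{lem-tau} applies to $Y=M'$, with $U_u$ given by a uniformizer of $D^{(u)}_u$. By \ref{prop-bad} (a),
$$M'/\tau M'\simeq\ker\nu/\im\nu\simeq M_0/(\im i+\ker\delta)\simeq M[W]/\delta i\,M[W].$$

Let $d=1$. We first show that $i$ is injective modulo $\lambda$. Let $Q\subset M[W]/\lambda$ be its kernel. Since $\ker\nu$ is saturated in $H_0$, the formula $\res\circ\,i=\Phi+W$ shows that $\Phi+W$ kills $\rho_\T\otimes Q$. Thus $\Phi e\otimes f+e\otimes Wf=0$ for $f\in Q$, and $f=0$.

So $Y=\coker(i:M[W]\to M_0)$ is torsion free, and lemma \ref{lem-tau} applies to it with $U_u=-W$. The image of $\ker(\nu|H_0)$ in $\rho_\T\otimes Y$ is saturated, hence equal to the kernel of $\nu$ there. By \ref{prop-bad} (b) we obtain $Y\simeq H_0/\ker\nu\simeq M'$ and
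$$Y/\tau Y\simeq\ker(\nu|H_0)/(\im\nu+iH[W])\simeq H[W]/(\Phi+W)H[W].$$
The basis $e,\Phi e$ identifies $H[W]$ with $M[W][\Phi]/(\Phi^2-T\Phi+qS)$. Setting $\Phi=-W$ gives the quotient of $M[W]$ by $W^2+TW+qS=Wt$.

In both cases the cokernel of $t$ has finite length, so $t$ is injective. Finally $T$, $q+1$ and $\tau$ lie in $\m$.
\end{proof}

\subsection{The exact form}
We now use the notation of \ref{sub-bad} with $z=v$.

\begin{thm}\label{thm-mazur}
Let $v\nmid\ell$ be split in $D$, and let $K$ be neat with $K_v=\GL_2(o_v)$. Then $\delta$ induces an isomorphism $M_0/\fa M_0\simeq M[W]$.
\end{thm}
\begin{proof}
The ideal $\fa$ kills $M$, so the map is defined. Choose an auxiliary place $u\neq v$. The assertion passes to coinvariants, so by lemma \ref{lem-proj} we may shrink $K$ outside $u$ and $v$. Let $\tilde M$, $\tilde M_0$, $\tilde H$, $\tilde H_0$ be the modules for $D^{(u)}$, with maximal and Iwahori level at $v$.

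{\it Step 1. Surjectivity, and also bijectivity, holds for $D$ if and only if it holds for $D^{(u)}$.}
Let $N_0\to N$ be a map of finite $\O$-modules. Suppose it commutes with a topologically nilpotent operator $t$ which is injective on $N$. By Nakayama's lemma it is onto if and only if it is onto modulo $t$. If it is onto with kernel $Q$, then its kernel modulo $t$ is $Q/tQ$. So it is bijective if and only if it is bijective modulo $t$. Apply this to two copies of the map for $D$ with the operator $t$ of \ref{prop-switch}, and to the map for $D^{(u)}$ with the operator $\tau$. The two reduced maps are identified by \ref{prop-switch}.

From now on we may assume $d=0$. Then $\delta$ is onto for $D$, hence for $D^{(u)}$. This holds for $\bar\rho^*$ as well. By duality, $\tilde H_0/i\tilde H[W]$ is torsion free.

{\it Step 2. If $\bar\xi\in\tilde H_0/\tau\tilde H_0$ is killed by $\nu$ and by $\Phi+W$, then $\bar\xi$ lies in the image of $\nu$.}
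The operator $\tau$ is invertible on $\tilde H_0\otimes E$. So it is injective on every torsion free quotient of $\tilde H_0$. This applies to $\tilde H_0/i\tilde H[W]$, and by \ref{prop-bad} (b) to $\tilde H_0/\im\nu$.

Lift $\bar\xi$ to $\xi$. Then $\nu\xi\in\tau\tilde H_0\cap\im\nu=\tau\im\nu$, so we can choose the lift in $\ker\nu$. By lemma \ref{lem-ires},
$$i(\res\xi)=(\Phi+W)\xi\in\tau\tilde H_0\cap i\tilde H[W]=\tau\, i\tilde H[W].$$
Hence $\res\xi\in\tau\tilde H[W]$, and $\xi\in\tau\ker\nu+\im\nu$.

{\it Step 3. The module $N=\ker(\delta:M_0\to M[W])$ is spanned by the coordinates of the elements of $\rho_\T\otimes N$ killed by $\nu$.}
By \ref{prop-bad} (a) at $v$, there is a $\T$-linear surjection $b:\rho_\T\otimes M'\to N$ with $b\sigma_v=b$. Let $e_1,e_2$ be a basis of $\rho_\T$. For $f\in M'$ put
$$\xi_f=e_1\otimes b(e_2\otimes f)-e_2\otimes b(e_1\otimes f)\in\rho_\T\otimes N .$$
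Since $b\sigma_v=b$, we have $\sigma_v\xi_f=\det\rho_\T(\sigma_v)\,\xi_f=\xi_f$. The coordinates of the $\xi_f$ span $N$.

{\it Step 4.} By \eqref{eq-new}, $\xi_f$ is also killed by $\Phi+W$. Proposition \ref{prop-switch} gives a surjection $M_0^{\oplus2}\to\tilde M_0/\tau\tilde M_0$ commuting with $W$. It maps $N^{\oplus2}$ onto the kernel of $\delta$ modulo $\tau$, because $\delta$ is onto and $t$ is injective. By step 2, the image of $\xi_f$ from either copy lies in the image of $\nu$. So its coordinates lie in $\fa(\tilde M_0/\tau\tilde M_0)$. By step 3, the kernel of $\delta$ on $\tilde M_0/\tau\tilde M_0$ is therefore $\fa(\tilde M_0/\tau\tilde M_0)$. The argument of step 1 completes the proof.
\end{proof}

\section{Proof of theorem C}\label{sec-C}
\subsection{The integral statement}
Let $\Xi$ be the finite set of characters $\chi$ of $o_v^\times$, of order prime to $\ell$, such that $\bar r|_{I_v}\otimes\chi$ is tame. Extend each of them to a Hecke character of finite order. Take $K^v$ so small that these characters are trivial on $\Nrd K^v$, that $\bK K^v$ is neat, and that $F^\times\cap\bK K^v\subset1+m_v$. The last condition can be met by Chevalley's theorem on units. Put $\cH=\varinjlim_{K_v}H(K_vK^v)$. Theorem C (1) follows from the next proposition by passing to the limit over $K^v$.

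\begin{prop}\label{prop-family}
For any family $\cA$ there is a unique $\bG$-map $\varphi:\cA\otimes_R\Wh\cH\to\cH$ inducing the identity on $\Wh$. It is an isomorphism.
\end{prop}
\begin{proof}
Put $\cH_1=\cA\otimes_R\Wh\cH$. It has no non-zero quotient with $\Wh=0$. This gives uniqueness, and hence naturality. The space $\cH\otimes\bar E$ is a direct sum of representations $\pi_x$, with $R$ acting through $x$. So F-2) gives a map $\varphi:\cH_1\to\cH\otimes\bar E$ inducing the inclusion on $\Wh$. The image of $\cH_1$ in $(\cH\otimes\bar E)/\cH$ has $\Wh=0$, so $\varphi$ takes values in $\cH$.

Choose $f_0\in\cA$ with $[f_0]=1$. Then $h\mapsto\varphi(f_0\otimes h)$ embeds $\Wh\cH$ into a single $H(K_vK^v)$. So $\Wh\cH$ is finite over $\O$, and $\cH_1$ is admissible over $\O$.

Let $N$ be the kernel or the cokernel of $\varphi$. Then $\bG$ acts on $N$ through the determinant. Under the prime-to-$\ell$ part of $o_v^\times$, $N$ is a direct sum of eigenspaces, each finite over $\O$. By Nakayama's lemma it suffices to show $(N\otimes\chi\circ\det)_\bK=0$ for all $\chi$ of order prime to $\ell$. If $\chi\notin\Xi$, then no $\pi_x\otimes\chi$ has an $\bI_1$-fixed vector, and this is clear. If $\chi\in\Xi$, multiplication by $\chi\circ\Nrd$ identifies $\cH\otimes\chi$ with the module $\cH$ for $\bar\rho\otimes\chi$, and $\cA\otimes\chi$ is a family for the twist. So it is enough to treat $\chi=1$.

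For any smooth module $N$, let $\delta_N:N_\bI\to N_\bK^{\oplus2}$ be the map $f\mapsto(Wf,f)$. If $\bG'$ acts trivially on $N$, then $\coker\delta_N\simeq N_\bK$. The group $\GL_2(k(v))$ acts freely on $X_{K(v)K^v}$. By lemma \ref{lem-proj}, $\cH^{K(v)}$ is projective over $\O[\GL_2(k(v))]$, and $\delta_\cH$ is the map $\delta:H_0\to H[W]$. By theorem \ref{thm-mazur} it is onto, with kernel $\fa\cH_\bI$. Surjectivity passes to quotients, so $(\coker\varphi)_\bK=0$. As this holds for all twists, $\varphi$ is onto.

Now let $N=\ker\varphi$. By projectivity, the sequence $0\to N\to\cH_1\to\cH\to0$ remains exact on $\bI$-coinvariants and on $\bK$-coinvariants. The snake lemma gives an exact sequence
$$\ker\delta_{\cH_1}\to\ker\delta_\cH\to N_\bK\to\coker\delta_{\cH_1}=0 .$$
By lemma \ref{lem-unr}, $\ker\delta_{\cH_1}$ contains $\fa(\cH_1)_\bI$. This maps onto $\fa\cH_\bI=\ker\delta_\cH$. Hence $N_\bK=0$.
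\end{proof}

\begin{cor}\label{cor-eigen}
Let $K^v$ be arbitrary, $V$ a smooth $\O[K^v]$-module of finite length, and $\mathfrak b$ an ideal of $\T$. Then $\varinjlim_{K_v}\cS(K_vK^v,V)_\m[\mathfrak b]\simeq\Pi(Q)$ for some $\T/\mathfrak b$-module $Q$.
\end{cor}
\begin{proof}
Take a sufficiently small normal open subgroup of $K^v$ acting trivially on $V$. Let $\cH^*$ be the module of \ref{prop-family} for $\bar\rho^*$ at this level. By duality, the left side consists of the smooth vectors in $\Hom_\O(\cH^*,V)^{K^v}[\mathfrak b]$. Since $\cH^*=\cA^*\otimes_R\Wh\cH^*$ naturally, we can take $Q=\Hom_\O(\Wh\cH^*,V)^{K^v}[\mathfrak b]$.
\end{proof}

\subsection{The mod $\ell$ statement}
We recall the definition of $\bar\pi(\bar r)$ from \cite[\S5]{EH}. To a lift $r_x$ one attaches $\pi_x$, unless $r_x$ is a twist of $1\oplus|\cdot|$. In that case one takes the reducible principal series with socle $\pi_x$. Call $x$ {\it generic} in the first case. The vectors with integral Kirillov function form a lattice. The reductions of these lattices have a common irreducible generic socle, and no other generic constituent. Their sum in the space of Whittaker functions is $\bar\pi(\bar r)$.

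\begin{prop}\label{prop-EH}
$\Pi(\F)\simeq\bar\pi(\bar r)$. If $\bar r$ is unramified, $\dim\Pi(\F)^\bK=1$.
\end{prop}
\begin{proof}
Let $\pi_1$ be the sum of the reductions for generic $x$. Dualizing the image of $\cA^*$ in $\pi_x^\vee$ shows that $\pi_1\subset\Pi(\F)$. Put $\pi_2=\Pi(\F)+\bar\pi(\bar r)$. It has $\dim\Wh\pi_2=1$, and \eqref{eq-ES} vanishes on $\pi_2^{\bI_1}$. We must show $\pi_1=\pi_2$. The group $\bG'$ acts trivially on $\pi_2/\pi_1$, and we are free to twist. So it suffices to prove $\dim\pi_2^{\bI_1}\leq\dim\pi_1^{\bI_1}$.

We may assume that the left side is non-zero. Then some lift is reducible and tame, and so is $\bar r=\mat{\eta_1}{b}{0}{\eta_2}$. By \eqref{eq-exp}, $\dim\pi_2^{\bI_1}$ is at most the dimension of the algebra $\mathcal B$ generated by the $U(a)$ on this space. The relation \eqref{eq-ES} gives
$$(U(g)-\eta_1(g))(U(h)-\eta_2(h))=0,\qquad b(g)(U(h)-\eta_1(h))=b(h)(U(g)-\eta_1(g)).$$
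Every non-zero $c\in\Hom(F_v^\times,\F)$ is the reduction of $(\chi-1)/\varepsilon$, for a tame character $\chi\equiv1$ with $\chi\neq|\cdot|^{\pm1}$ and a suitable scalar $\varepsilon$.

Suppose that $\bar r$ is scalar, and after a twist trivial. The first relation gives $\dim\mathcal B\leq1+\dim\Hom(F_v^\times,\F)$. The lifts $1\oplus\chi$ show that the constant function and every $c$ have the form $a\mapsto[U(a)f]$ with $f\in\pi_1^{\bI_1}$. So the bound is attained by $\pi_1$.

Suppose that $\bar r$ is not scalar, and choose the basis so that $b\neq0$. The second relation gives $U(g)=\eta_1(g)+b(g)\epsilon$ for a fixed $\epsilon\in\mathcal B$. Hence $\dim\mathcal B\leq2$, and equality forces $\bar r$ to have abelian image. If the image is abelian, $\bar r$ has a lift whose $\pi_x$ is a tame irreducible principal series. For $\eta_1\neq\eta_2$ take a diagonal lift, and for $\eta_1=\eta_2$ take a twist of $\mat{1}{(\chi-1)/\varepsilon}{0}{\chi}$. Thus $\dim\pi_1^{\bI_1}\geq2$. If the image is not abelian, then $\eta_1=\eta_2(1)$, and Kummer theory gives a tame lift of Steinberg type. Thus $\dim\pi_1^{\bI_1}\geq1$.

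Finally let $\bar r$ be unramified. A generic unramified lift shows that $\Pi(\F)^\bK\neq0$. The sum $\Pi(\F)^\bK+W\Pi(\F)^\bK$ is direct, since $\Pi(\F)^{\bG'}=0$. It lies in $\Pi(\F)^{\bI_1}$, which has dimension at most $3$.
\end{proof}

We deduce theorem C (2). Let $\cS$ be its left side, and put $\bar\pi_v=\bar\pi(\bar\rho|_{G_v})$. By \ref{cor-eigen} and \ref{prop-EH}, $\cS$ is an increasing union of sums of copies of $\bar\pi_v$. The representation $\bar\pi_v$ is finitely generated and has only scalar endomorphisms. So the evaluation map $\bar\pi_v\otimes\Hom_\bG(\bar\pi_v,\cS)\to\cS$ is bijective. This property passes to direct summands, so we can split off the factors at any finite set of places successively. Since $\bar\pi_v^\bK$ is a line at the unramified places, these decompositions are compatible as the set grows. Their limit is the restricted tensor product.

\section{Proof of theorem B}
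By \cite{C4}, $\rho$ is the specialization of $\rho_\T$ along a homomorphism $\T\to A$. Let $\mathfrak b$ be its kernel, and let $Q$ be as in \ref{cor-eigen}. Put $r=\rho|_{G_v}$ and
$$P_c=\cA^*_{K_1(v^c)} .$$
The $\rho$-eigenspace in level $K_1(v^c)K^v$ is $\Hom_R(P_c,Q)$. By hypothesis $\lambda^{n-1}Q\neq0$. An element of $Q$ with annihilator $\lambda^n$ generates a direct summand, because $A$ is self-injective. So theorem B is equivalent to the following local statement.

\begin{prop}\label{prop-cond}
The $R$-module $A$ is a quotient of $P_c$ if and only if $c\geq\Art r$.
\end{prop}

We need a lemma, proved by the geometric method applied to deformation rings in \cite{Sn}. In this section $\Phi$ and $1+\nu$ denote the images of $\Fr_v$ and $\sigma_v$ under the universal lift or its specializations.

\begin{lem}\label{lem-B}
Assume that $\bar r(I_v)$ is unipotent. Then
$$B=R^\square[U]/\big(\det\nu,\ \det(\Phi-U),\ \nu(\Phi^\dagger-U)\big)$$
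is reduced and $\O$-flat. The locus where $\nu=0$ and the eigenvalues of $\Phi$ have ratio $q$ is nowhere dense in $\Spec B[1/\ell]$.
\end{lem}
\begin{proof}
$R^\square$ is a completed local ring of the scheme of pairs of invertible matrices $(1+\nu,\Phi)$ on which $\Theta=(1+\nu)\Phi-\Phi(1+\nu)^q$ vanishes. By excellence it suffices to treat $B_0/(\Theta)$, where $B_0$ is the quotient of $\O[\GL_2\times\GL_2][U]$ by the three displayed relations.

These relations are the $2\times2$ minors of the $4\times2$ matrix with blocks $\nu$ and $\Phi-U$. So $B_0$ is the ring of functions on the scheme $Z$ of tuples $(\cL,\nu,\Phi,U)$, where $\cL\in\mathbb P^1$ is a line killed by $\nu$ and $\Phi-U$. Before the determinants are inverted, $Z$ is the product of the affine line and the total space of $\cL^{\oplus4}$ over $\mathbb P^1$. Hence $H^1(Z,\cL^{-j})=0$ for $j\geq0$, and $H^0(Z,\cL^{-2})$ is generated over $B_0$ by $H^0(\mathbb P^1,\cL^{-2})$.

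In a local basis adapted to $\cL$, write $1+\nu=\mat{1}{b}{0}{\zeta}$ and $\Phi=\mat{U}{b'}{0}{U'}$. Then $\tr\Theta$ is a unit times $\zeta^{q-1}-1$. Let $Z_1$ be its divisor. By the vanishing of $H^1$, the ring of functions on $Z_1$ is $B_0/(\tr\Theta)$, and $H^0(Z_1,\cL^{-2})$ is still generated by $H^0(\mathbb P^1,\cL^{-2})$. On $Z_1$ the matrix $\Theta$ is a section of $\cL^2$, with local equation
$$b\,\big(U'-U(1+\zeta+\dots+\zeta^{q-1})\big)+b'(1-\zeta).$$
This is non-zero on every fiber over $\O[\zeta]/(\zeta^{q-1}-1)$, and it is square-free on the fibers of characteristic zero. So it defines a Cartier divisor $Z_2\subset Z_1$ which is reduced and $\O$-flat. The entries of $\Theta$ span the image of $H^0(\mathbb P^1,\cL^{-2})$, so they generate the ideal of functions vanishing on $Z_2$. Thus $B_0/(\Theta)$ embeds into the ring of functions on $Z_2$. The last assertion is visible from the local equation.
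\end{proof}

\begin{proof}[Proof of proposition \ref{prop-cond}]
Put $s=\sw\bar r$. There are surjections $P_{c+1}\to P_c$. By definition \ref{dfn-art}, $j(r)\leq1$ if and only if there is $\alpha\in A$ such that
\begin{equation}\label{eq-j}
(r(\sigma)-1)(r(\phi)^\dagger-\alpha)=0\qquad\text{for all $\sigma\in I_v$ and $\phi\in\Fr_vI_v$.}
\end{equation}

{\it The case $c=0$.} If $A$ is a quotient of $P_0$, then $r$ is unramified, by lemma \ref{lem-unr} for $\cA^*$. Conversely, an unramified $r$ has a generic unramified lift $x:R\to\O$. Then $P_0\otimes_x\O$ has positive rank, and so it maps onto $A$.

From now on $c\geq1$. Let $J\subset K_1(v^c)$ be the subgroup on which the determinant has order prime to $\ell$ in $k(v)^\times$. Its pro-order is prime to $\ell$. By \eqref{eq-exp} for $\Pi(\F)$ and Nakayama's lemma, $\cA^*_J$ is cyclic over the $R$-algebra generated by the transposes of the $U(a)$. So $P_c$ is cyclic over $R[U]$.

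If $P_c\neq0$, then $\pi_x^J\neq0$ for some $x$. A twist of $\pi_x$ by a character of $\ell$-power order then has conductor at most $c$. Hence $P_c=0$ for $1\leq c<\Art\bar r$, and in particular for $1\leq c\leq s$.

{\it The case $c=s+2$.} For every $x$, the sum of $\cond\pi_x$ and the degree of the Euler factor of $\pi_x$ is $s+2$. By the theory of newforms, $\pi_x^{K_1(v^c)}$ contains a non-zero vector killed by $U$. So the cyclic $R$-module $P_c/UP_c$ is non-zero at every $x$. It is therefore isomorphic to $R$, and maps onto $A$.

{\it The case $c=s+1$.} We must show that $A$ is a quotient of $P_c$ if and only if \eqref{eq-j} holds. There are three possibilities.

(a) $\bar r^{I_v}=0$. Then $P_c=0$, since $\Art\bar r=s+2$. Also $r^{I_v}=0$, so \eqref{eq-j} would force $r(\phi)$ to be independent of $\phi$. This is false.

(b) $\bar r^{I_v}\neq0$, and $\bar r(I_v)$ is not unipotent. The prime-to-$\ell$ part of inertia splits $r_R$ as $\chi_1\oplus\chi_2$, with $\bar\chi_1$ unramified and $\bar\chi_2$ ramified of conductor $c$. Each $\pi_x^J$ is a line, on which $U(a)$ acts by $\chi_1(a)$. So $\cA^*_J$ is free of rank one over $R$, and
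$$P_c\simeq R/(\chi_1(a)-1:a\in o_v^\times).$$
Thus $A$ is a quotient of $P_c$ exactly when $\chi_1$ becomes unramified over $A$. On the summand $\chi_2$, condition \eqref{eq-j} says that $\chi_1(\phi)=\alpha$ for all $\phi$. So the two conditions agree.

(c) $\bar r(I_v)$ is unipotent. Then $c=1$. By lemma \ref{lem-ES}, $P_1$ is a cyclic $B$-module. At a point $(x,U)$ of $B[1/\ell]$, $r_x$ has an unramified subrepresentation of dimension one with Frobenius eigenvalue $U$. Outside the locus described in lemma \ref{lem-B}, $x$ is generic, and so $\pi_x^{K_1(v)}$ has an eigenvector with this eigenvalue. By lemma \ref{lem-B} it follows that $P_1\simeq B$.

Let $\beta:B\otimes_RA\to A$ be an $A$-linear surjection. The source is spanned by $1$ and the unit $U$. After composing $\beta$ with multiplication by a unit, we may assume $\beta(1)=1$. With $\alpha=\beta(U)$ we get
\begin{equation}\label{eq-j2}
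\det\nu=0,\qquad\nu(\Phi^\dagger-\alpha)=0\qquad\text{over $A$.}
\end{equation}
Conversely assume \eqref{eq-j2}. Define $\beta$ on $A[U]/\det(\Phi-U)$ by $\beta(1)=1$ and $\beta(U)=\alpha$. It kills the entries of $\nu(\Phi^\dagger-U)$. Their $A$-span is an ideal, because $(\Phi^\dagger-U)U=(\Phi^\dagger-U)\Phi$. So $\beta$ factors through $B\otimes_RA$.

Finally \eqref{eq-j2} is equivalent to \eqref{eq-j}, since $1+\nu$ generates $r(I_v)$ and $\nu\nu^\dagger=\det\nu$.
\end{proof}

\section{Proof of theorem A}\label{sec-A}
Let $D$ be split at all finite places, so that $d\equiv[F:\Q]\bmod 2$. Let $V$ be a stable $\O$-lattice in the algebraic representation of weight $(k,w)$, on which $K$ acts through its components above $\ell$. Put $\bar V=V/\lambda V$. The representation $\pi$ gives a primitive $K$-invariant class in the cohomology of $V$ at a neat level. Reducing it shows that $\bar\rho$ occurs in level $K$ and weight $\bar V$.

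Apply theorem B, with $n=1$, at the finitely many places where $K_v\neq K'_v$. We find that $\bar\rho$ occurs in level $K'$ and weight $\bar V$. Let $f$ be an eigenclass. The rest of the proof uses only the existence of $f$ and $\omega$. It follows the treatment of torsion in \cite{DT} and \cite{DR}.

In case (4) we may twist so that $w=0$. Then $f$ is an $\F$-valued function on the finite set $X_{K'}$. So $H^0(X_{K'},\O)_\m\neq0$, and we are done.

In the other cases let $K^1=\prod K^1_v\subset K'$ be an open subgroup, to be chosen below. Let $C$ be $F^\times$ in case (3), and $(\A_F^\infty)^\times$ otherwise. We let $C$ act on $V$ by the inverse of the $\ell$-adic character attached to $\omega$. This extends $V$ to a representation of $K^1C/F^\times$. The eigenvalues of the $S_z$ show that $f$ is invariant under $K^1C$.

Take a neat normal open subgroup $K''\subset K^1$ acting trivially on $\bar V$. Put $\Delta=K^1C/K''F^\times$. Then $f$ is a non-zero $\Delta$-invariant element of
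$$H^d(X_{K''},V)_\m/\lambda=H(K'')\otimes\bar V .$$
Suppose that the stabilizers of $\Delta$ on $X_{K''}$ have order prime to $\ell$. By lemma \ref{lem-proj}, the $\O$-free module $H^d(X_{K''},V)_\m$ is projective over $\O[\Delta]$. So $f$ lifts to a $\Delta$-invariant class. This yields $\pi'$ of infinity type $(k,w)$ giving $\bar\rho$, with a $K^1$-fixed vector, and with $\omega_{\pi'}=\omega$ if $C=(\A_F^\infty)^\times$.

If a stabilizer has order divisible by $\ell$, there is an element $\gamma\in D_+^\times\cap gK^1Cg^{-1}$ of order $\ell$ modulo $F^\times$, for some $g$. Then $L'=F(\gamma)$ is one of the finitely many fields in the definition of badly dihedral representations. We have two constraints on $\gamma$.
\begin{itemize}
\item[(a)] If $y\nmid\ell$ and $K^1_y\subset K_0(y)$, then $y$ splits in $L'$. Indeed, the ratio of the eigenvalues of $\gamma$ is a primitive $\ell$-th root of unity. So the corresponding element of $K_0(y)$ has distinct eigenvalues in $k(y)$, and Hensel's lemma applies.
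\item[(b)] If $C=F^\times$, we can scale $\gamma$ into $gK'g^{-1}$. Then $\gamma$ is a unit, and $N_{L'/F}(\gamma-1)\in\fn$.
\end{itemize}

Let $L'$ be one of these fields from which $\bar\rho$ is not induced. Then $\bar\rho(G_{L'})$ spans $M_2(\F)$, so $\tr\bar\rho$ does not vanish identically outside $G_{L'}$. Choose a place $y'\nmid\ell$, inert in $L'$, with $K'_{y'}$ maximal and $\tr\bar\rho(\Fr_{y'})\neq0$. Note that $q_{y'}\equiv-1\bmod\ell$. We impose the level $K_0(y')$ on $K^1$. By (a), this excludes $L'$.

It does not raise the conductor of $\pi'$. Indeed, if $\pi'_{y'}$ were an unramified twist of $\St$, then $\tr\bar\rho(\Fr_{y'})$ would be a multiple of $1+q_{y'}$, hence zero. Doing this for all $L'$ proves case (1).

If $\bar\rho$ is badly dihedral, only the field $L$ remains. It is excluded by (a) in case (2), and by (b) in case (3). In general it is excluded by (a) once we impose the level $K_0(y)$. This completes the proof of theorem A.

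\section{Proof of theorem A$'$}
\subsection{The representations}
In case (i), $F$ has discriminant $169$, and $2$ is inert. In case (ii), $F$ has discriminant $993=3\cdot331$. There $2$ is inert, $3=\mathfrak p^2\mathfrak q$, and each of $5$ and $7$ is a product of primes of degrees one and two. Both fields have class number one by Minkowski's bound. In case (ii), the primes of norm at most $7$ are generated by $\theta$, $\theta-1$, $\theta-2$ and $\theta+1$.

Let $\zeta$ be $\sqrt{-1}$ in case (i) and $\zeta_3$ in case (ii). Put $\mathfrak o=\O_F[\zeta]$ and
$$\mathcal P=\mathrm{Pic}(\mathfrak o)=(\A_L^\infty)^\times/L^\times\hat{\mathfrak o}^\times .$$
Complex conjugation acts on $\mathcal P$ by inversion.

We claim that $\O_L^\times=\O_F^\times\langle\zeta\rangle$. For a unit $\gamma$, the ratio $\gamma/\bar\gamma$ is a root of unity in $L$, hence a power of $(1-\zeta)/(1-\bar\zeta)$. So $\gamma\in F^\times(1-\zeta)^j$ for some $j$. Some prime of $F$ above $\ell$ is unramified over $\Q$. It ramifies in $L$, with uniformizer $1-\zeta$, so $j$ is even. Finally $(1-\zeta)^2\in F^\times\zeta$.

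In case (i), $\mathfrak o=\O_L$. The cubic extension of $\Q(\sqrt{-1})$ of conductor $3+2\sqrt{-1}$ is different from $L$. It becomes unramified over $L$ by Abhyankar's lemma. So $\mathcal P$ has an element of order $3$.

In case (ii), $F_{\mathfrak p}=\Q_3(\sqrt{993})$, and $-331$ is not a square modulo $3$. So $\mathfrak p$ is inert in $L$, the relative discriminant of $L$ is $\mathfrak q$, and $\mathfrak o$ has conductor $\mathfrak p$. By the claim, $\F_9^\times/\F_3^\times$ embeds into $\mathcal P$. So $\mathcal P$ has an element of order $4$.

In both cases there is a character $\eta:\mathcal P\to\F^\times$ with $\eta^2\neq1$. The representation $\bar\rho=\mathrm{Ind}_{G_L}^{G_F}\eta$ is irreducible and unramified outside $\ell$, and $\det\bar\rho(\Fr_z)=q_z$ for $z\nmid\ell$.

\subsection{Modularity}
Let $D$ be split at $\iota$ and at all finite places. Embed $L$ in $D$, with fixed point $z_0\in\mathfrak H$. Choose a maximal order of $D$ whose intersection with $L$ is $\mathfrak o$, and let $K$ be the unit group of its completion. We regard $X_K$ as an orbifold. The points $[z_0,a]$ for $a\in\mathcal P$ are distinct, and their stabilizers have order $\ell$, by the claim.

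Let $e_a\in H_1(X_K,\F)$ be the class of a small positive loop around $[z_0,a]$. By the standard presentation of a Fuchsian group, the coefficients in any linear relation among the $e_a$ are constant on each connected component. The points given by $a$ and $\bar a=a^{-1}$ lie on the same component, since $a$ and $\bar a$ have the same norm. Therefore
$$e_\eta=\sum_{a\in\mathcal P}\eta(a)e_a\neq0 .$$

We compute $T_z$ for $z\nmid\ell$, as transfer to level $K_0(z)$ followed by the second projection. The points above $[z_0,a]$ correspond to the orbits of $\zeta$ on $\mathbb P^1(k(z))$. A free orbit gives a point with trivial stabilizer, and contributes nothing. If $z$ is inert in $L$, there is no fixed line, and $T_ze_a=0$. If $z$ splits as $z_1z_2$, there are two fixed lines, and $T_ze_a=e_{az_1}+e_{az_2}$. Hence $T_ze_\eta=\tr\bar\rho(\Fr_z)e_\eta$, while $S_z=1$.

By duality this system of eigenvalues appears in the orbifold cohomology $H^1(X_K,\F)$. Since $\bar\rho$ is irreducible, the Hochschild--Serre spectral sequence shows that it occurs in level $K$ and trivial weight. The argument of section \ref{sec-A}, with $\omega=1$, now shows that $\bar\rho$ is given by a cuspidal representation of parallel weight two, with trivial central character and conductor dividing $y$.

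\subsection{The genus}
It remains to show that the components of $X_K$ have genus zero. They are conjugate over $F$, so they have a common genus $g$. Let $h$ be their number. By the Gauss--Bonnet formula and Shimizu's area formula (see \cite{Vo}),
$$h(2g-2)+\sum_x\Big(1-\frac1{n_x}\Big)=\frac{4\,d_F^{3/2}\,\zeta_F(2)}{(2\pi)^6}.$$
Here $d_F$ is the discriminant, and $x$ runs over the elliptic points, of orders $n_x$.

In case (i) the sum is at least $3/2$. The right side is less than $0.143\,(\pi^2/6)^3<1$.

In case (ii), $\mathcal P$ gives at least four points of order $3$, and an optimal embedding of $\O_L$ gives a fifth. So the sum is at least $10/3$. From the splitting of $2$, $3$ and $5$ we get
$$\zeta_F(2)\leq\frac{64}{63}\cdot\Big(\frac98\Big)^2\cdot\frac{25}{24}\cdot\frac{625}{624}\cdot\Big(\frac{8\pi^2}{75}\Big)^3<1.566 .$$
So the right side is less than $2.035\cdot1.566<3.19$.

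In both cases $g=0$. By the Jacquet--Langlands correspondence there is no cuspidal representation of parallel weight two and conductor one. This proves theorem A$'$.

\begin{thebibliography}{DoT}
\bibitem[BD]{BD} M. Bertolini and H. Darmon, Iwasawa's main conjecture for elliptic curves over anticyclotomic $\Z_p$-extensions, Ann. of Math. 162 (2005).
\bibitem[BZ]{BZ} J.-F. Boutot and T. Zink, The $p$-adic uniformization of Shimura curves, preprint (1995).
\bibitem[Bu]{Bu} K. Buzzard, On level-lowering for mod 2 representations, Math. Res. Lett. 7 (2000).
\bibitem[BDJ]{BDJ} K. Buzzard, F. Diamond and F. Jarvis, On Serre's conjecture for mod $\ell$ Galois representations over totally real fields, Duke Math. J. 155 (2010).
\bibitem[CP]{CP} M. Camporino and A. Pacetti, Congruences between modular forms modulo prime powers, arXiv:1312.4925.
\bibitem[C1]{C1} H. Carayol, Sur la mauvaise r\'eduction des courbes de Shimura, Compositio Math. 59 (1986).
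\bibitem[C2]{C2} H. Carayol, Sur les repr\'esentations $\ell$-adiques associ\'ees aux formes modulaires de Hilbert, Ann. Sci. \'Ecole Norm. Sup. 19 (1986).
\bibitem[C3]{C3} H. Carayol, Sur les repr\'esentations galoisiennes modulo $\ell$ attach\'ees aux formes modulaires, Duke Math. J. 59 (1989).
\bibitem[C4]{C4} H. Carayol, Formes modulaires et repr\'esentations galoisiennes \`a valeurs dans un anneau local complet, Contemp. Math. 165 (1994).
\bibitem[DY]{DY} S. Dahmen and S. Yazdani, Level lowering modulo prime powers and twisted Fermat equations, arXiv:1009.0284.
\bibitem[DR]{DR} F. Diamond and D. Reduzzi, Crystalline lifts of two-dimensional mod $p$ automorphic Galois representations, arXiv:1509.04979.
\bibitem[DT]{DT} F. Diamond and R. Taylor, Lifting modular mod $\ell$ representations, Duke Math. J. 74 (1994).
\bibitem[DoT]{DoT} A. Dotto and J. Thorne, On the modularity of residually reducible Galois representations of rank 2, arXiv:2610.41764.
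\bibitem[Du]{Du} N. Dummigan, Level-lowering for higher congruences of modular forms, preprint.
\bibitem[E]{E} M. Emerton, Local-global compatibility in the $p$-adic Langlands programme for $\GL_{2/\Q}$, preprint (2011).
\bibitem[EH]{EH} M. Emerton and D. Helm, The local Langlands correspondence for $\GL_n$ in families, Ann. Sci. \'Ecole Norm. Sup. 47 (2014).
\bibitem[F]{F} K. Fujiwara, Level optimization in the totally real case, arXiv:math/0602586.
\bibitem[G]{G} T. Gee, Automorphic lifts of prescribed types, Math. Ann. 350 (2011).
\bibitem[H1]{H1} D. Helm, On maps between modular Jacobians and Jacobians of Shimura curves, Israel J. Math. 160 (2007).
\bibitem[H2]{H2} D. Helm, Whittaker models and the integral Bernstein center for $\GL_n$, Duke Math. J. 165 (2016).
\bibitem[HM]{HM} D. Helm and G. Moss, Converse theorems and the local Langlands correspondence in families, Invent. Math. 214 (2018).
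\bibitem[J1]{J1} F. Jarvis, Mazur's principle for totally real fields of odd degree, Compositio Math. 116 (1999).
\bibitem[J2]{J2} F. Jarvis, Level lowering for modular mod $\ell$ representations over totally real fields, Math. Ann. 313 (1999).
\bibitem[J3]{J3} F. Jarvis, Optimal levels for modular mod 2 representations over totally real fields, Doc. Math., Extra Volume Coates (2006), 533--550.
\bibitem[MS]{MS} J. Manning and J. Shotton, Ihara's lemma for Shimura curves over totally real fields via patching, Math. Ann. 379 (2021).
\bibitem[Ra]{Ra} A. Rajaei, On the levels of mod $\ell$ Hilbert modular forms, J. reine angew. Math. 537 (2001).
\bibitem[Ri]{Ri} K. Ribet, On modular representations of $\mathrm{Gal}(\bar\Q/\Q)$ arising from modular forms, Invent. Math. 100 (1990).
\bibitem[Sn]{Sn} A. Snowden, Singularities of ordinary deformation rings, Math. Z. 288 (2018).
\bibitem[Ta]{Ta} R. Taylor, On Galois representations associated to Hilbert modular forms, Invent. Math. 98 (1989).
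\bibitem[Th]{Th} J. Thorne, Automorphy of some residually dihedral Galois representations, Math. Ann. 364 (2016).
\bibitem[TW]{TW} P. Tsaknias and G. Wiese, Topics on modular Galois representations modulo prime powers, arXiv:1612.05017.
\bibitem[Va]{Va} Y. Varshavsky, $p$-adic uniformization of unitary Shimura varieties II, J. Differential Geom. 49 (1998).
\bibitem[Vo]{Vo} J. Voight, Shimura curves of genus at most two, Math. Comp. 78 (2009), 1155--1172.
\bibitem[Wi]{Wi} G. Wiese, On Galois representations of weight one, Doc. Math. 19 (2014).
\end{thebibliography}
\end{document}
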